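\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Optimal Ball Packing Density of Hyperbolic 4-space
\footnote{Mathematics Subject Classification: 52C17, 52C22, 51M10. \newline
Keywords and phrases: Coxeter group, horoball, hyperbolic geometry, packing density.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every periodic or isometry-invariant random packing of $\HH^4$ by horoballs, or by congruent balls of any radius, has density at most $5\sqrt2/\pi^2=0.71644896\dots$. The horoball packings of this density, which Kozma and Szirmai found to be optimal for Coxeter simplex tilings, are therefore optimal among all packings. The previous upper bound was $0.73046\dots$.
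\end{abstract}

\section{Introduction}

A basic problem of discrete geometry asks how densely congruent balls can be packed in a space of constant curvature. In hyperbolic space $\HH^n$ the answer depends on the radius $r\in(0,\infty]$, where $r=\infty$ stands for horoballs. The optimal ball packing density $\delta_{opt}$ of $\HH^n$ is the supremum over all radii.

Density in $\HH^n$ has to be defined with care. We follow Bowen and Radin \cite{BR}: the density of a random packing with isometry-invariant distribution is the probability that a fixed point is covered. A periodic packing, one whose symmetry group has finite covolume, becomes such a random packing when it is moved by a random isometry. Its density is then the covered fraction of a fundamental domain.

B\"or\"oczky \cite{B78} bounded the density by the simplicial density $d_n(r)$, see also Kellerhals \cite{K98}. This gives $\delta_{opt}$ for $n=2$ and $n=3$ \cite{FTL}, \cite{BF}, where the regular ideal simplex tiles space. In $\HH^4$ it does not tile, and $d_4(\infty)=0.73046\dots$. Kozma and Szirmai \cite{KS} determined the densest horoball packings of the asymptotic Coxeter simplex tilings of $\HH^4$. They disproved the value $0.69098\dots$ conjectured by L.~Fejes T\'oth \cite{FTL}, and recorded the bounds
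$$0.71644896\ldots\le\delta_{opt}\le0.73046\dots.$$
Szirmai \cite{Sz} found the same lower bound in the ideal 24-cell tiling, and dimensions $5$ to $9$ are treated in \cite{KS5}, \cite{KS69}. To our knowledge neither bound for $\HH^4$ has been improved since.

We show that the lower bound is the true value (Theorem \ref{main}). The plan is modeled on Marchal's approach \cite{M} to the Kepler conjecture, as carried out by Hales \cite{DSP}. From there we take the truncation of Dirichlet--Voronoi cells at $\sqrt2$, and the idea of correcting volumes by a weighted count of neighbors. We also use the following \emph{local annulus inequality}, rescaled here by $1/2$. Its computer-assisted proof is in \cite{DSP} and was formally verified in \cite{Fly}.

\begin{theorem}[T.~C.~Hales]\label{hales}
If $x_1,\dots,x_N\in\EE^3$ have mutual distances at least $1$ and $1\le|x_j|\le1.26$, then $\sum_j(1.26-|x_j|)/0.26\le12$.
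\end{theorem}

We apply it to the common neighbors of two balls in $\HH^4$. The rest of the proof needs no computer: convexity reduces each estimate to values of elementary functions at a few stated points.

\section{Four Dimensional Hyperbolic Geometry}

\subsection{Balls and Horoballs in the Lorentzian Model}

Let $\HH^4$ be the upper sheet of $\langle x,x\rangle=-1$ in $\EE^{1,4}$. Fix $r\in(0,\infty]$ and put
$$K=1/\sinh^2r,\qquad k=K/(1+K),\qquad T(y)=1-ky.$$
For horoballs $K=k=0$ and $T=1$. For a future-pointing vector $v$ with $\langle v,v\rangle=-K/4$ and for $x\in\HH^4$, write
$$2v=u_v\,x+z_v,\qquad z_v\perp x,\qquad R_v=|z_v|=\sqrt{u_v^2-K}.$$
The set $B_v=\{x: R_v(x)\le1\}$ is a horoball if $K=0$, as in \cite{EP}. If $K>0$, then $R_v=\sinh d/\sinh r$, where $d$ is the distance from $x$ to $[v]$, so $B_v$ is a ball of radius $r$. A packing is a set of such vectors with
$$g_{vv'}:=\langle v-v',v-v'\rangle\ge1\qquad(v\ne v').$$
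We call $1-R_v(x)^{-2}$ the \emph{level} of $x$ with respect to $v$. The enlarged ball $B_v^+=\{R_v<\sqrt2\}$ consists of the points of level less than $1/2$. The truncated Dirichlet--Voronoi cell
$$\cD_v=\{x\in B_v^+: u_v(x)\le u_{v'}(x)\text{ for all }v'\}$$
is convex and contains $B_v$. Since the vectors are separated, a bounded set meets only boundedly many $B_v^+$.

\subsection{Clusters}\label{sec:clusters}

A \emph{cluster} is a set $\sigma$ of $m\ge2$ vectors of the packing whose enlarged balls have a common point. Let $E_\sigma$ be the nonnegative matrix with zero diagonal and entries $g_{vv'}-1$. Put
$$y_1(\ep)=\frac{\ep}{1+\ep},\quad y_2(\ep)=\frac{1+\ep}4,\quad y_3(\ep)=\frac1{3-\ep},\quad y_4(\ep)=\frac{3-\ep}{8-4\ep}.$$

\begin{lemma}\label{cluster}
We have $m\le5$, and $I-E_\sigma$ is positive definite. Define the \emph{excess} $\ep_\sigma\in[0,1)$ by
\begin{equation}\label{excess}
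\frac{2\ep_\sigma}{1-\ep_\sigma}=\one^T(I-E_\sigma)^{-1}\one-m=\sum_{i\ge1}\one^TE_\sigma^i\one.
\end{equation}
Some positive combination $o_\sigma\in\HH^4$ of the vectors of $\sigma$ has level $y_{m-1}(\ep_\sigma)$ with respect to all of them, and lies in no other enlarged ball.
\end{lemma}

\begin{proof}
Since $4g_{vv'}=|z_v-z_{v'}|^2-(u_v-u_{v'})^2$, we have $\langle z_v,z_{v'}\rangle<0$ at each point of $B_v^+\cap B_{v'}^+$. Hence $m\le5$. Let $o_\sigma$ minimize $\max_{v\in\sigma}u_v$. The gradient of $u_v$ is $-z_v$, so at $o_\sigma$ a convex combination $\sum c_vz_v$ over the maximizing indices vanishes. Taking the product with $z_{v'}$ shows that every $v'$ with $o_\sigma\in B_{v'}^+$ occurs in it with $c_{v'}>0$.

Thus the $z_v$, $v\in\sigma$, have a common length $R<\sqrt2$. As they are pairwise obtuse, $c$ spans their linear relations. Their Gram matrix is $2(I-E_\sigma)-(2-R^2)\one\one^T$. So $I-E_\sigma$ is positive definite and $2(I-E_\sigma)c=(2-R^2)\one$. This gives $\one^T(I-E_\sigma)^{-1}\one=2/(2-R^2)$, which is the formula for the level.
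\end{proof}

In particular $\sigma$ spans a Euclidean simplex in $\EE^{1,4}$ with circumdiameter $R$. We call clusters with $2,3,4,5$ elements \emph{edges}, \emph{triangles}, \emph{tetrahedra} and \emph{simplices}. An edge has excess $g_{vv'}-1$. By \eqref{excess} the excess is monotone under inclusion.

\begin{lemma}\label{shares}
The edges of a cluster $\sigma$ can be given nonnegative weights of sum $1$ so that $\ep_{\sigma'}\ge w_{\sigma'}\ep_\sigma$ for each subcluster $\sigma'$, where $w_{\sigma'}$ is the total weight of the edges of $\sigma'$.
\end{lemma}

\begin{proof}
Write $X(E)=2\ep(E)/(1-\ep(E))$ for the quantity \eqref{excess}. Then
\begin{equation}\label{var}
X(E)=\max_c\,\bigl(c^TEc-|c-\one|^2\bigr),
\end{equation}
with the maximum at $c=(I-E)^{-1}\one$. The vector $c-\one=Ec$ is nonnegative with sum $X$. If $c_i$ is maximal, then $(Ec)_i\le\sum_jE_{ij}c_i\le\sum_{j\ne i}(Ec)_j$. So no entry of $Ec$ exceeds $X/2$, and
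$$\frac d{ds}X(sE)\Big|_{s=1}=c^TEc=X+|Ec|^2\le X+X^2/2.$$
This says that $\ep(sE)/s$ is nonincreasing in $s$.

We may assume $E=E_\sigma\ne0$. Take weights proportional to $E_{ij}c_ic_j$. Let $E'$ be $E_{\sigma'}$ extended by zeros. If $E'\neq 0$, choose $s\ge1$ with $X(sE')=X(E)$. Then $\ep_\sigma\le s\ep_{\sigma'}$, and \eqref{var} gives $s\,c^TE'c\le c^TEc$, that is, $sw_{\sigma'}\le1$.
\end{proof}

The face $\cF_\sigma=\bigcap_{v\in\sigma}\cD_v$ is convex of dimension $5-m$ and has $o_\sigma$ in its relative interior. On it $u_v(x)=u_v(o_\sigma)\cosh d(x,o_\sigma)$. Its boundary consists of points of level $1/2$ and of faces $\cF_{\sigma'}$ with $\sigma'\supset\sigma$, and $o_{\sigma'}$ is the perpendicular foot of $o_\sigma$ on $\cF_{\sigma'}$.

For a tetrahedron $\tau$, the point $o_\tau$ divides $\cF_\tau$ into two \emph{half-segments}. Each ends either at level $1/2=y_4(1)$ or at $o_\sigma$ for a simplex $\sigma\supset\tau$. At each such $o_\sigma$ exactly five half-segments end, one for each tetrahedron of $\sigma$.

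\subsection{Volume Formulas}\label{sec:vol}

With $\theta=\arccos\frac13$, put
$$F=\frac{\pi^2}{5\sqrt2}=1.3957728\dots,\qquad \nu=\frac{\pi^2}{120(2\pi-5\theta)}-\frac\pi5=0.0122908\dots.$$
Let $O(y)\subset\EE^3$ be the orthoscheme whose successive vertices have squared norms $0,\frac14,\frac13,y$. Let $\varphi$ be its dihedral angle at the first edge and $\Omega$ its solid angle at $0$. In the upper half-space model, the region over $O(y)$ and above the unit hemisphere has volume $\frac13\int_{O(y)}(1-|\xi|^2)^{-3/2}d\xi$.

Together, $O(\frac38)$ and $O(\frac12)$ form one of the $48$ chambers of the Voronoi cell of the face-centered cubic lattice with minimal distance $1$. The region over their union is the Coxeter simplex $\overline S_4=[4,3^{2,1}]$, of volume $\pi^2/1440$ \cite{JKRT}. The horoball of heights at least $1$ touches its bottom facet and meets it in volume $\sqrt2/288$. The orbit of this horoball is the packing of \cite[Section 3.1]{KS}, and has density exactly $1/F$.

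We will need the identities
\begin{equation}\label{sharp}
\int_{O(y)}\bigl((1-|\xi|^2)^{-3/2}-F\bigr)d\xi+\nu\Bigl(\frac\varphi6-\Omega\Bigr)=0\qquad\text{for }y=\tfrac38,\ \tfrac12.
\end{equation}
The region over $O(\frac38)$ is $1/120$ of the regular ideal simplex, whose volume is $\frac{2\pi}3(2\pi-5\theta)$ \cite{HM}. Here $\vol O=\sqrt2/288$, $\varphi=\theta/2$ and $\Omega=(3\theta-\pi)/6$, so the first identity is the definition of $\nu$. The two left sides add up to zero, since the packing has density $1/F$, the angles $\varphi$ add up to $\pi/2$, and the solid angles add up to $\pi/12$.

Finally let
$$h(x)=\frac3x\Bigl(\frac1{\sqrt{1-x}}-\frac{\arcsin\sqrt x}{\sqrt x}\Bigr)=\sum_{i\ge0}h_ix^i,\qquad h_0=1,\quad\frac{h_{i+1}}{h_i}=\frac{(i+\frac32)^2}{(i+1)(i+\frac52)}.$$
Then $\rho^3h(\rho^2)/3=\int_0^\rho t^2(1-t^2)^{-3/2}dt$, and $6\arcsin(\sqrt x)/\sqrt x$ is a primitive of $h$. Let $H(y,x)$ be the mean of $h$ between $x$ and $y$. Comparing coefficients gives $(1-x)h'\le0.9h$, hence
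\begin{equation}\label{hscale}
h(1-gx)\ge g^{-0.9}h(1-x)\qquad(g\ge1,\ 0<gx\le1).
\end{equation}

\section{Density Estimates for Clusters}

We bound the volume attached to each edge from below by a sum over the triangles containing it. We then regroup these terms by triangles, by tetrahedra, and by simplices.

\subsection{A Weighted Kissing Inequality}

Let $L$ be the convex piecewise linear function on $[0,\infty)$ with vertices
$$(0,1),\quad(\tfrac18,0.635),\quad(\tfrac14,0.325),\quad(\tfrac13,0.18),\quad(0.46,0.05),\quad(\tfrac7{12},0)$$
that vanishes beyond $\frac7{12}$. Its initial slope is $-2.92$. Put $L=1$ on $(-\infty,0)$.

\begin{lemma}\label{kiss}
Let $\omega_1,\dots,\omega_N\in\EE^3$ be unit vectors and $\eta_j\ge0$, with $2\,\omega_i\cdot\omega_j\le\sqrt{(1+\eta_i)(1+\eta_j)}$ for $i\ne j$. Then $\sum_jL(\eta_j)\le12$.
\end{lemma}

\begin{proof}
We may assume $N\ge13$ and $\eta_1\le\dots\le\eta_N\le\frac7{12}$. Put $\xi=\eta_{13}$, $D=\eta_1+\dots+\eta_{12}$ and $M=1-L$. We must show $\sum M(\eta_j)\ge N-12$. As $M$ is concave,
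\begin{equation}\label{core}
\sum_{j\le12}M(\eta_j)\ge\max\bigl(M(D),\tfrac{12}7D\bigr).
\end{equation}

\emph{Step 1: an area bound} (compare \cite[Section 6.5]{DSP}). The caps about the $\omega_j$ with radii $\rho_j$, where $2\cos2\rho_j=1+\eta_j$, do not overlap, because $\cos$ is log-concave. The normal fan of the convex hull of the points $\omega_j/\cos\rho_j$ divides the sphere into convex polygons containing the caps, with at most $6N-12$ sides in total. (A flat hull is handled by perturbation.) An $m$-gon containing a cap has at least the area of the circumscribed regular $m$-gon \cite{FTL}, which is
$$2\pi-2m\arcsin\Bigl(\frac{\sqrt{3+\eta}}2\sin\frac\pi m\Bigr)\ge0.909-\eta+\frac{6-m}{30}.$$
Indeed, for $m=3,\dots,8$ the values at $\eta=0$ exceed $1.19$, $1.01$, $0.9425$, $0.9091$, $0.89$, $0.87$. The derivative in $\eta$ is at least $-1.2$ for $m=3$, at least $-1.04$ for $m=4$, and at least $-1$ otherwise. For $m\ge9$ the area of the cap suffices. Summing,
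\begin{equation}\label{area}
\sum\eta_j\ge0.909N-12.17.
\end{equation}
Since $M(\eta)\ge\frac{12}7\eta$, this settles $N\ge16$.

\emph{Step 2: thirteen points.} Put $\ell(\eta)=(1-\eta)^{-1/2}$ and $\ell_j=\ell(\eta_j)$. The points $\ell_j\omega_j$ have squared distances at least $\ell_i^2+\ell_j^2-\sqrt{(2\ell_i^2-1)(2\ell_j^2-1)}\ge1$. Theorem \ref{hales} gives
\begin{equation}\label{sym}
\sum_{j\le m}(\ell_j-1)\ge0.26(m-12)\qquad\text{if }\eta_m\le\tfrac13.
\end{equation}
For $0\le x\le0.216$ put $\ell_*=2.26-\ell(x)\ge\ell(x)$ and
$$\Xi(x)=\frac{(\ell_*^2+\ell(x)^2-1)^2}{\ell_*^2(2\ell(x)^2-1)}-1=(\ell_*^2-1)\frac{1-x}{1+x}+\frac{x^2}{\ell_*^2(1-x^2)}.$$
Suppose $D<x$ and $\xi\le\Xi(x)$. The function $(\ell_*^2+\ell^2-1)/\sqrt{2\ell^2-1}$ decreases for $1\le\ell\le\ell_*$, so $\ell_*\omega_{13}$ has distance at least $1$ from $\ell_j\omega_j$ for $j\le12$. By convexity $\sum_{j\le12}(\ell_j-1)<\ell(x)-1$. These thirteen points contradict Theorem \ref{hales}. Hence $\xi\ge\Xi(D)$ if $D<0.216$.

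The function $\Xi$ is convex. Its first summand has second derivative at least $\ell_*\ell^3\bigl(4(1+x)^{-2}-\frac32(1+x)^{-1}\bigr)$, and the second is a product of nonnegative increasing convex functions. At $x=0.03$, $0.14$, $0.2$ we have
$$\Xi\approx0.51775,\ 0.31332,\ 0.23467,\qquad \Xi'\approx-2.2229,\ -1.5039,\ -1.1144.$$
These three tangents show that $\Xi$ lies above the polygon with vertices
\begin{equation}\label{polygon}
(0,\tfrac7{12}),\quad(0.08,0.4),\quad(\tfrac18,\tfrac13),\quad(0.17,0.268),\quad(0.216,0.216).
\end{equation}
The inequality $M(D)\ge L(\xi)+L(\max(\xi,\frac13))$ holds when $(D,\xi)$ is one of these vertices. By convexity and monotonicity it holds above the polygon, and whenever $D,\xi\ge0.216$. In the remaining case $\xi<0.216$, we use that $M$ is a concave function of $\ell-1$. Then \eqref{sym} gives $\sum_{j\le13}M(\eta_j)\ge0.26\,M(0.216)/(\ell(0.216)-1)>1.18$. So in all cases
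\begin{equation}\label{thirteen}
\Sigma:=\sum_{j\le13}M(\eta_j)\ge1+L\bigl(\max(\xi,\tfrac13)\bigr).
\end{equation}

\emph{Step 3: $N\le14$.} Inequality \eqref{thirteen} suffices unless $N=14$ and $\eta_{14}\le\frac13$. In that case \eqref{sym} gives $\sum(\ell_j-1)\ge0.52>2(\ell(\frac13)-1)+\ell(\frac18)-1$. By concavity $\sum M(\eta_j)\ge2M(\frac13)+M(\frac18)>2$.

\emph{Step 4: $N=15$.} Now $\sum\eta_j\ge1.46$ by \eqref{area}. We have $M(\eta)\ge2.46\eta$ on $[0,\frac13]$ and $L(\eta)\le0.72(\frac7{12}-\eta)$ on $[\frac13,\frac7{12}]$. If $\eta_{14}\le\frac13$, then $\sum M(\eta_j)\ge2.46(1.46-\eta_{15})+\frac{12}7\eta_{15}>3$. If $\xi\le\frac13\le\eta_{14}$, then $\Sigma\ge1.18$ and
$$L(\eta_{14})+L(\eta_{15})\le0.72\bigl(\tfrac76-1.46+\Sigma/2.46\bigr)\le\Sigma-1.$$
Let finally $\xi\ge\frac13$. We show that $\Lambda=\sum_{j\ge13}L(\eta_j)$ is at most the right side of \eqref{core}. If $\xi\ge0.46$, the first side of \eqref{polygon} gives $\Lambda\le3L(\xi)\le\min(2.8D,0.15)\le M(D)$. Otherwise we use $L(\eta)\le0.406(\frac7{12}-\eta)+0.621(0.46-\eta)_+$ on $[\frac13,\frac7{12}]$. This gives
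$$\Lambda\le0.406(0.29+D)+\begin{cases}1.242(0.46-\xi)&\text{if }\eta_{15}\ge0.46,\\ 0.621(D-0.08)&\text{if }\eta_{15}<0.46.\end{cases}$$
In the first case it suffices, by concavity, to check $(D,\xi)=(0.053,0.46)$, $(0.08,0.4)$, $(\frac18,\frac13)$ and $(\frac7{12},\frac13)$. The bounds there are below $0.14$, $0.23$, $0.33$, $0.52$, and so below $M(D)$. In the second case $D>0.08$, and the bounds at $D=0.08$ and $\frac7{12}$ are below $0.16$ and $0.67$. For $D>\frac7{12}$ use $\frac{12}7D$ in \eqref{core}.
\end{proof}

\subsection{Edges}

Fix an edge $\alpha=\{v,v'\}$ with excess $e$, and put $g=1+e$, $y_1=y_1(e)$. For a triangle $t\supset\alpha$ with excess $\ep$, put $y_2=y_2(\ep)$ and define $a>0$ and $\eta=\eta(e,\ep)$ by
\begin{equation}\label{eta}
1-\eta=(1-\ep)\frac{1+e}{1-e},\qquad a^2=g(y_2-y_1)=\frac{(1-e)(1+\eta)}4.
\end{equation}
The Euclidean triangle $t$ is acute. By the law of sines, $a$ is the cosine of its angle opposite $\alpha$. Note that $(1-e)/2\le a\le1/\sqrt2$.

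\begin{lemma}\label{link}
$\sum_{t\supset\alpha}L(\eta(e,\ep_t))\le12$.
\end{lemma}

\begin{proof}
For $t_j=\alpha\cup\{v_j\}$ put $P_j=g_{vv_j}$, $P_j'=g_{v'v_j}$ and $C_j=P_j+P_j'-g=2a_j\sqrt{P_jP'_j}$. Let $\zeta_j$ be the projection of $v_j$ to $\{v,v'\}^\perp\cong\EE^3$. Subtracting the components along $v-v'$ and $v+v'$, we find
$$2g\langle\zeta_i,\zeta_j\rangle=P_iP_j'+P_jP_i'-g\,g_{v_iv_j}-\tfrac12k'C_iC_j,\qquad k'=K/(K+g),$$
also for $i=j$. Expanding in the nonnegative numbers $P_j-1$, $P_j'-1$ gives $P_iP_j'+P_jP_i'-g\le C_iC_j/(1-e)$. So $\omega_j=\zeta_j/|\zeta_j|$ satisfy, for $i\neq j$,
$$2\,\omega_i\cdot\omega_j\le\frac{(4/(1-e)-2k')\,a_ia_j}{\sqrt{(1-k'a_i^2)(1-k'a_j^2)}}\le\sqrt{(1+\eta_i)(1+\eta_j)}.$$
The last step uses $(1+\eta-2k'a^2)/(1-k'a^2)\le1+\eta$, which holds as $\eta\le1$. Now apply Lemma \ref{kiss} to the numbers $\max(\eta_j,0)$.
\end{proof}

We use this inequality with multiplier $\nu\kappa(e)$, where
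$$\kappa=\chi\gamma,\qquad\chi(e)=(1-8e)_+,\qquad\gamma(e)=1-3.25e+2.64e^2.$$
For $y\geq y_2$ put $n=y-y_2$ and
$$Y_e(y)=1-\sqrt{\frac{y_2-y_1}{y-y_1}}=\frac n{y-y_1+\sqrt{(y-y_1)(y_2-y_1)}}.$$
If $e\le\frac18$ and $y\ge\frac13$, then
\begin{equation}\label{Y}
\frac{Y_0}{Y_e}\ge\frac{1-3y_1+\sqrt{(1-3y_1)(1-4y_1)}}2\ge\gamma(e),
\end{equation}
the second inequality following from $\sqrt{(1-2e)(1-3e)}\ge1-2.5e-0.56e^2$. Define
\begin{equation}\label{s}
s(e,\ep,y)=\frac a6\int_{a^2}^{g(y-y_1)}\bigl(h(x)-Fg^{-3/2}\bigr)dx+\nu\kappa(e)\Bigl(\frac{L(\eta)}6-Y_e(y)\Bigr).
\end{equation}
By \eqref{hscale}, the first term of \eqref{s} is at least
\begin{equation}\label{first}
\frac{na}6\bigl(g^{0.1}H(y,y_2)-Fg^{-1/2}\bigr).
\end{equation}

Let $\cC$ be the cone over $\cF_\alpha$ from the (possibly ideal) center of $B_v$. Put $\cS(\alpha)=\vol\cC-F\vol(\cC\cap B_v)$. By symmetry, $v'$ gives the same value. On the boundary of the two-dimensional face $\cF_t$ let $y$ be the level, let $\varphi$ be the polar angle at $o_t$, and put $d\psi=\sqrt{T(y)/T(y_2)}\,d\varphi$. On this boundary $y_3(\ep_t)\le y\le\frac12$.

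\begin{proposition}\label{edge}
There is a constant $c_r>0$, depending only on $r$, such that
$$c_r\,\cS(\alpha)\ge\sum_{t\supset\alpha}\int_{\partial\cF_t}s(e,\ep_t,y)\,d\psi.$$
\end{proposition}

\begin{proof}
Put $V(d)=3\sinh^{-3}d\int_0^d\sinh^3=\tanh d\,\bigl(1-(1+\cosh d)^{-2}\bigr)$, with $V(\infty)=1$. Consider a volume element $dx$ of $\cF_\alpha$ at level $y'=1-R^{-2}$ and at distance $d$ from the center of $B_v$. The ray from the center makes an angle with cosine $\sqrt g/R$ with its normal. So the element contributes $\frac{\sqrt g}{3R}(V(d)-FR^{-3}V(r))\,dx$ to $\cS(\alpha)$. Moreover
$$V(d)/V(r)\ge\tanh d/\tanh r=T(y')^{-1/2}.$$

Use the Cayley--Klein model of the hyperplane of $\cF_\alpha$, centered at $o_\alpha$. A point of level $y'$ has squared norm
\begin{equation}\label{klein}
\rho^2=\frac{g(y'-y_1)}{(1+K)T(y')}.
\end{equation}
With $d\Omega$ the solid angle at $o_\alpha$, we have $dx=\rho^2(1-\rho^2)^{-2}d\rho\,d\Omega$, hence
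$$\frac{\sqrt g}R\,dx=\frac{d\mu\,d\Omega}{(1+K)^{3/2}\,T(y_1)\sqrt{T(y')}},\qquad d\mu=\frac{\sqrt{y'-y_1}\,dy'}{2(1-y')^{3/2}}.$$
Put $y_*=1-F^{-2/3}<0.2$ and $c_r=3(1+K)^{3/2}\sqrt{T(y_*)}/V(r)$. Both $1-F(1-y')^{3/2}$ and $\sqrt{T(y_*)/T(y')}-1$ pass from nonpositive to nonnegative values at $y_*$. Also $T(y')^{-1/2}-1\ge ky'/2$. So a ray from $o_\alpha$ that leaves $\cF_\alpha$ at level $y''$ contributes to $c_r\cS(\alpha)$, per unit solid angle, at least
$$\frac{j(y'')+j_+(y'')+\nu\kappa(e)}{T(y_1)},$$
where
$$j(y'')=\int_{y_1}^{y''}\bigl(1-F(1-y')^{3/2}\bigr)d\mu-\nu\kappa(e),\qquad j_+(y'')=0.447\,k\int_{y_1}^{y''}y'\,d\mu.$$

By Lemma \ref{link}, and since $d\psi\le d\varphi/T(y_1)$, the constant term contributes
$$\frac{4\pi\nu\kappa(e)}{T(y_1)}\ge\sum_t\int\frac{\nu\kappa(e)L(\eta)}6\,d\psi.$$
For rays ending at level $\frac12$ the other two terms may be dropped. Indeed \eqref{hscale} gives $j(\frac12)\ge\frac13(\frac1g-\frac12)^{3/2}(h(\frac12)-F)-\nu\kappa(e)\ge0$, because $h(\frac12)>1.82$ and $\kappa=0$ for $g\ge\frac98$.

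The remaining rays end on the faces $\cF_t$. By \eqref{klein} their solid angle is $d\Omega=T(y_1)\,dY_e(y'')\,d\varphi/\sqrt{T(y_2)T(y'')}$. A thin sector of $\cF_t$ ending at level $y$ thus contributes $d\psi$ times
\begin{equation}\label{sector}
\int_{y_2}^y\frac{j+j_+}{\sqrt{T(y)T(y'')}}\,dY_e(y'').
\end{equation}
Put $J=\int_{y_2}^yj\,dY_e$ and $J_+=\int_{y_2}^yj_+\,dY_e$. Then $J=s-\nu\kappa L(\eta)/6$, so it remains to show that \eqref{sector} is at least $J$. For horoballs the two are equal.

In general, $j+j_+$ and the weight in \eqref{sector} both increase, as $y_2>y_*$. By Chebyshev's inequality \eqref{sector} is at least $w(J+J_+)$ for some $1\le w\le1/T(y)$. So it suffices to show $J_+\ge ky\max(-J,0)$. We have $H=H(y,y_2)\ge1.3568+0.74(y-\frac13)$. From \eqref{Y} and \eqref{first},
$$-J\le\frac{\nu\chi(e)\,n}{y+\sqrt{yy_2}}+\frac n{6\sqrt2}\bigl(Fg^{-1/2}-1.3568\bigr)_+\le(0.0198+0.0046)(1-e)n.$$
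The measure $d\mu\,dY_e$ has mass at least $naH/6\ge(1-e)nH/12$. Without the increasing factor $(1-y')^{-3/2}$ it is the measure of a Euclidean cone, for which $y'$ has mean $y_1+0.3(y+y_2-2y_1)\ge0.3(y+\frac14)$. Since $(y+\frac14)H\ge2.2y$, we obtain $J_+\ge0.0245\,ky(1-e)n$, as required.
\end{proof}

\subsection{Triangles}

For a triangle $t$ with excess $\ep$ and edge excesses $e_1\le e_2\le e_3$, put $S(t,y)=\sum_is(e_i,\ep,y)$. When $\ep=0$ we have $S=(y-\frac14)f(y)$, where
$$f(y)=U_0(y)+\frac\nu{2(y-\frac14)},\qquad U_0(y)=\frac{H(y,\frac14)-F}4-\frac{3\nu}{y+\sqrt y/2}.$$
On $[\frac13,\frac12]$,
\begin{equation}\label{f}
U_0'>0.34,\qquad f\text{ is convex},\qquad-0.0057<f<0.0136,\qquad f(\tfrac12)>0.
\end{equation}
To see this, note that $1/(y+\sqrt y/2)$ is completely monotone, with second derivative below $20$ on this interval. Hence $f''>\nu(64-60)$ and $U_0'$ is convex. The values $0.34663$, $0.34287$, $0.34220$, $0.34363$ of $U_0'$ at $0.35$, $0.375$, $0.4$, $0.42$ give the first claim. Since $f'(\frac38)<0$, we get $f\ge U_0(\frac38)-0.34/8+2\sqrt{0.17\nu}>-0.0057$. Finally $f(\frac13)\approx0.00472$ and $f(\frac12)\approx0.01358$.

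Let $\Gamma$ be the concave piecewise linear function on $[0,1]$ with vertices
$$(0,0),\quad(\tfrac18,0.0098),\quad(\tfrac14,0.0167),\quad(1,0.0437).$$
Its slopes are $0.0784$, $0.0552$ and $0.036$.

\begin{proposition}\label{triangle}
If $y_3(\ep)\le y\le\frac12$, then $S(t,y)\ge n\,\bigl(f(y)+\Gamma(\ep)\bigr)$.
\end{proposition}

We first eliminate the $e_i$. Put
$$c_1=\sqrt{1+\ep}+\frac{1-\ep}2(1+\ep)^{0.1},\qquad c_2=\frac{3+\ep}{2\sqrt{1+\ep}},$$
$$U(\ep,y)=\frac{c_1H(y,y_2)-Fc_2}6-\frac{2\nu}{y+\sqrt{yy_2}},\qquad X=\frac{L(\ep)}6-Y_0(y).$$

\begin{lemma}\label{iso}
If $y_3(\ep)\le y\le\frac12$, then
$$S(t,y)\ge nU(\ep,y)+\tfrac\nu3L(\ep)+\nu\chi(\ep)(X-0.055\ep).$$
\end{lemma}

\begin{proof}
Let $\vartheta$ be the angle of $t$ opposite an edge. Then $a=\cos\vartheta$ and $g=\sin^2\vartheta/(1-y_2)$. The functions $\cos\vartheta\sin^{0.2}\vartheta$ and $-\cot\vartheta$ are concave on $(0,\frac\pi2]$, so \eqref{first} is concave in $\vartheta$. The three angles add up to $\pi$, and each is bounded below by the condition $g\ge1$. Hence the sum of the three terms \eqref{first} is least for $(e_1,e_2,e_3)=(0,0,\ep)$, where it equals $n(c_1H-Fc_2)/6$.

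Put $\eta_i=\eta(e_i,\ep)$ and $X_i=\gamma(e_i)L(\eta_i)/6-Y_0$. By \eqref{Y}, it remains to prove
\begin{equation}\label{goal}
\sum_i\chi(e_i)X_i\ge(2+\chi(\ep))X-0.055\,\ep\chi(\ep).
\end{equation}
Only edges with $e_i\le\frac18$ contribute. On $[0,\frac18]$ the function $\gamma$ decreases and equals $L(e)-0.33e\chi(e)$. Expanding the exponential to fourth order also gives $\gamma(e)\exp(5.84e)\ge1+2.5e$ there.

If $\eta_i<0$, then $L(\eta_i)=1$, and so $X_i\ge X-0.055\ep\chi(\ep)$. This can happen only for $i=3$, since \eqref{excess} gives $\ep/(1-\ep)\ge2e_2/(1-e_2)$, which means $\eta_2\ge0$. Next, $L(\eta)/(1-\eta)^{2.92}$ is nonincreasing on $[0,1)$, as one checks at the left end of each linear piece. So if $\eta_i\ge0$, then \eqref{eta} gives $L(\eta_i)\ge L(\ep)\exp(5.84e_i)$, and
$$X_i\ge X+2.5\,e_iL(\ep)/6.$$

Suppose $X\le0$. Lemma \ref{shares} gives $\sum e_i\ge\ep$, hence $\sum\chi(e_i)\le2+\chi(\ep)$, and \eqref{goal} follows.

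Suppose $X>0$. From $y\ge y_3(\ep)$ we get $Y_0\ge(1-\ep)^2/8$. Since $L(\ep)\le\frac34(1-\ep)^2$ for $\ep\ge0.18$, we have $\ep<0.18$. Then $L(\ep)\le1-2.75\ep$, and $e_i\le\ep/(2-\ep)\le0.55\ep$ for $i=1,2$. For these $i$,
$$6Y_0\ge\tfrac34(1-\ep)^2\ge\tfrac{11}{16}(1+2\ep)(1-2.75\ep)\ge\bigl(\tfrac{11}{16}+2.5e_i\bigr)L(\ep).$$
This says $8X\le2.5\chi(e_i)L(\ep)/6$, whence $\chi(e_i)X_i\ge X$. As $\chi(e_3)\ge\chi(\ep)$, we obtain \eqref{goal} again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{triangle}]
Fix $y\in[\frac13,\frac12]$. Regard $U$ as a function of $\ep\in[0,1]$, and let primes denote derivatives in $\ep$. Put
$$W=U-\Gamma-f(y),\qquad G=nW+\tfrac\nu3L(\ep).$$

\emph{Step 1: dependence on $\ep$.} Differentiate $H=\int_0^1h((1-u)y_2+uy)\,du$ and use the convexity of the derivatives of $h$. We get $0.187\le H'\le0.38$ and $H''\le0.216$. Also $H'\ge0.229$ for $\ep\ge\frac13$, and $H''\le0.13$ for $\ep\le\frac13$. The last term of $U$ is concave, so
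$$6U''\le c_1''H+2c_1'H'+c_1H''-Fc_2''.$$
Both $c_1''$ and $-Fc_2''$ increase. At $\ep=\frac18,\frac12,1$ the first is below $-0.33$, $-0.215$, $-0.141$, and the second is below $-0.633$, $-0.284$, $-0.123$. Always $c_1\le1.51$, $c_1'\le0.05$ and $H\ge1.35$, while $c_1\le1.49$, $c_1'<0$ and $H\ge1.46$ for $\ep\ge\frac12$. Hence $U$ is concave on $[0,1]$, and $U''\le-0.14$ on $[0,\frac18]$.

Similarly $6U'\ge c_1'H+c_1H'-Fc_2'$, where $H\le1.7$ for $\ep\le\frac47$. This gives $U'(\frac14)>0.06$ and $U'(\frac47)>0.037$. So $W'\ge0$ on $[\frac18,\frac47]$. Therefore $G''=nU''-W'/2\le0$ between consecutive points of $\{\frac18,\frac14,\frac13,0.46,\frac47\}$, as long as $n\ge0$.

\emph{Step 2: the nodes.} For fixed $\ep$ the function $U-U_0$ is convex in $y$. Indeed, $3/(y+\sqrt y/2)-2/(y+\sqrt{yy_2})$ is completely monotone. Also $c_1H(y,y_2)-\frac32H(y,\frac14)$ is a power series in $y$ with nonnegative coefficients. This holds because $c_1\ge\frac32(1-0.06\ep)$, while $h_{i+1}/(i+2)\ge0.45h_i/(i+1)$ shows that each coefficient of $H(y,y_2)$ is at least $1+0.1125\ep$ times that of $H(y,\frac14)$.

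Table \ref{tab1} lists minorants $U-U_0\ge m_0-m_1(y-y_0)$, obtained by slightly lowering the tangent at $y_0$. Thus
\begin{equation}\label{node}
\frac Gn+\Gamma\ge m_0-m_1(y-y_0)+\frac{\nu L(\ep)}{3(y-y_2)}-\frac\nu{2(y-\frac14)}.
\end{equation}
After clearing denominators, comparing the right side with a constant is a cubic inequality in $y$. In the first five rows, the minimum over $\max(\frac13,y_2)<y\le\frac12$ is attained near $0.345$, $0.371$, $0.380$, $0.392$, $0.402$, and exceeds $\Gamma(\ep)$ as the table shows.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$\ep$&$y_0$&$m_0$&$m_1$&Lower bound for \eqref{node}&$\Gamma(\ep)$\\ \hline
$1/8$&0.35&0.03358&0.0388&0.00988&0.0098\\
$1/4$&0.375&0.04470&0.0298&0.01678&0.0167\\
$1/3$&0.375&0.05154&0.0274&0.01992&0.0197\\
$0.46$&0.4&0.05997&0.0177&0.02441&0.02426\\
$4/7$&0.4&0.06672&0.0141&0.02841&$0.02827\dots$\\
$1$&0.4&0.08510&0.0003&--&0.0437\\ \hline
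\end{tabular}
\caption{Data for Proposition \ref{triangle}.}\label{tab1}
\end{table}

So $G\ge0$ at each of these five nodes with $n>0$. Also $G\ge0$ where $n=0$. By Step 1, $G\ge0$ for all $\frac18\le\ep\le\frac47$ with $n\geq 0$. If $\ep\ge\frac47$, then $y\ge\frac7{17}$ and $\nu/(2y-\frac12)<0.038$. The last two rows, checked at $y=\frac7{17}$ and $\frac12$, give $W\ge0$ at $\ep=\frac47$ and at $\ep=1$, hence in between. With Lemma \ref{iso} this proves the proposition for $\ep\ge\frac18$.

\emph{Step 3: $\ep\le\frac18$.} We have $8(U(\frac18,y)-U(0,y))\ge0.0575+0.0499+0.0056=0.113$. Here the term $c_1H$ is estimated at $y=\frac13$, as Step 2 permits, and the last term of $U$ at $y=\frac12$. So the chord of $W$ over $[0,\frac18]$ has slope at least $0.0346$. By Step 1, $W$ exceeds this chord by at least $0.07\ep(\frac18-\ep)$.

Let $X_0$ be the value of $X$ at $\ep=0$. Since $G(0)=-\nu X_0$ and $G(\frac18)\ge0$, it follows that
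$$G\ge\chi(\ep)\Bigl(-\nu X_0+\frac\ep8\Bigl(\frac{0.0346}4+0.07\bigl(y-\tfrac9{32}\bigr)\Bigr)\Bigr).$$
The coefficient of $\ep\chi(\ep)$ is at least $0.00153+0.00875(y-\frac13)$. On the other hand $\sqrt{y_2}\ge\frac12+0.2426\ep$, so
$$\nu(X_0-X+0.055\ep)\le\nu\ep\Bigl(\frac{13}{24}-\frac{0.2426}{\sqrt y}\Bigr)\le\ep\bigl(0.0015+0.0078(y-\tfrac13)\bigr).$$
Hence $G+\nu\chi(\ep)(X-0.055\ep)\ge0$, and Lemma \ref{iso} completes the proof.
\end{proof}

\subsection{Tetrahedra and Simplices}

Consider a half-segment of a tetrahedron $\tau$ with excess $p$. It ends at a level $y_4(q)$ with $p\le q\le1$. Let
$$\Phi(\tau,q)=\sum_{t\subset\tau}\int S(t,y)\,d\psi,$$
the integrals being taken along the half-segment. Write $y=y_3(p)+z^2$ on it, and put
$$b(\ep)=\sqrt{y_3(p)-y_2(\ep)},\qquad Z=Z(p,q)=\sqrt{y_4(q)-y_3(p)},$$
$$\bar f(p,q)=\int_0^1f\bigl(y_3(p)+Z^2u^2\bigr)du.$$
By \eqref{klein}, the angle at $o_t$ measured from $o_\tau$ satisfies $\tan\varphi=(z/b)\sqrt{T(y_2)/T(y)}$ with $b=b(\ep_t)$. Differentiating gives $d\psi=b\,dz/n$, for every radius $r$. So Proposition \ref{triangle} yields
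\begin{equation}\label{Phi}
\Phi(\tau,q)\ge Z\sum_{t\subset\tau}b(\ep_t)\bigl(\bar f(p,q)+\Gamma(\ep_t)\bigr).
\end{equation}
For $p=0$ the right side is $-4A(q)$, where $A(q)=-Z(0,q)\bar f(0,q)/\sqrt{12}$. The number $-A(q)/3$ is the left side of \eqref{sharp} for $y=y_4(q)$, written in polar coordinates. Hence
$$A(0)=A(1)=0.$$
From $\bar f(0,0)=0$ and $U_0'>0.34$ we get, with $\bar y=y_3(p)+Z^2/3$,
\begin{equation}\label{mean}
\bar f(p,q)\ge-0.09725+0.34\bigl(\bar y-\tfrac14\bigr)+\frac\nu2\int_0^1\frac{du}{y_3(p)-\frac14+Z^2u^2}.
\end{equation}

\begin{lemma}\label{A}
$A(q)\le\bar A(q):=10^{-4}\min\bigl(2.7q,\ 2.48-1.3q,\ 12.1(1-q)\bigr)$.
\end{lemma}

\begin{proof}
We have $A'(q)=-f(y_4(q))\,w(q)$, where $w(q)=\frac18(2-q)^{-3/2}(1+q)^{-1/2}$ is increasing and convex. For $q\le\frac14$ this gives $A(q)\le0.0057\,q\,(w(0)+w(\frac14))/2\le2.7\cdot10^{-4}q$.

For $q\ge\frac14$ we have $f'(y_4)>0.038>-6f(y_4)$ by \eqref{f}. Since $w'/w\le6y_4'$, it follows that $A$ is concave on $[\frac14,1]$. The three bounds now come from its tangents at $\frac14$, $\frac34$ and $1$. There $10^4A'\approx2.64$, $-1.299$, $-12.002$, and \eqref{mean} gives $10^4A(\frac34)\le1.505$.
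\end{proof}

Put $\lambda(p)=\sqrt{1+p}+1-p\le2-p/2$ and $Q(p)=(3-p)\sqrt{2-p}/(1-p)$. Let $\phi$ be the piecewise linear function on $[\frac18,1]$ given by Table \ref{tab2}.

\begin{table}[ht]
\centering
\begin{tabular}{|c|r|r|r|}
\hline
$p$&$\phi(p)$&$10^4\times$ left side of \eqref{large}&$10^4\times$ right side\\ \hline
0.125&$-0.00396$&9.0&8.1\\
0.25&$-0.0057$&18.7&17.5\\
0.37&$-0.0057$&29.7&28.4\\
0.45&$-0.0053$&38.4&37.5\\
0.55&$-0.0041$&54.2&52.0\\
0.62&$-0.0026$&71.1&65.7\\
0.73&$-0.0003$&86.9&77.4\\
0.89&$0.007$&147.6&143.5\\
1&$0.012$&169.7&129.1\\ \hline
\end{tabular}
\caption{Data for Lemma \ref{means}. Left sides are rounded down, right sides up.}\label{tab2}
\end{table}

\begin{lemma}\label{means}
Let $p\le q\le1$. If $p\le\frac18$, then
\begin{equation}\label{small}
(1-p)\Gamma(p)+\lambda(p)\bigl(\bar f(p,q)-\bar f(0,q)\bigr)\ge0.0174\,p.
\end{equation}
If $\frac18\le p<1$, then $\bar f(p,q)\ge\phi(p)$ and
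\begin{equation}\label{large}
(1-p)\Gamma(p)+\lambda(p)\phi(p)\ge\tfrac{16}3\bar A(p)Q(p).
\end{equation}
\end{lemma}

\begin{proof}
Let $p\le\frac18$, and put $\Delta=y_3(p)-\frac13=p/(9-3p)$ and $x=\frac1{12}+\frac{u^2}{24}$. By convexity of $f$, the difference in \eqref{small} is at least
$$\int_0^1\Bigl(f\bigl(\tfrac14+x+\Delta(1-u^2)\bigr)-f\bigl(\tfrac14+x\bigr)\Bigr)du.$$
Put $I_1=\int_0^1du/x\approx10.4450$ and $I_2=\int_0^1(1-u^2)x^{-2}du\approx81.330$. By \eqref{f} and the Cauchy--Schwarz inequality, the integral is at least
$$0.226\Delta+\frac\nu2\Bigl(\frac{I_1^2}{I_1+I_2\Delta}-I_1\Bigr)\ge\frac{0.226p}{9-3p}-\frac{0.5p}{9+4.78p}\ge-(0.0305-0.036p)\,p.$$
This implies \eqref{small}.

Next we show $\bar f\ge\phi$. In \eqref{mean} apply $1/x\ge2/x_0-x/x_0^2$ with $x_0=\frac1{10}+\frac{u^2}{16}$. As $y_4\le\frac12$, we get $\bar f\ge0.00671-0.109(y_3(p)-\frac14)$. This bound is concave in $p$ and exceeds $\phi$ at $\frac18$ and $\frac14$. On $[\frac14,0.37]$ use \eqref{f}.

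For $p\ge0.37$ we have $\bar y>0.387$, where $f$ increases. Jensen's inequality gives $\bar f\ge f\bigl(\frac23y_3(p)+\frac13y_4(p)\bigr)$, a convex function of $p$. At $p=0.4$, $0.5$, $0.6$, $0.85$ its values are approximately
$$-0.005505,\quad-0.004631,\quad-0.002950,\quad0.005229,$$
and its slopes are $0.0048$, $0.0127$, $0.0210$, $0.0458$. These tangents lie above $\phi$ on $[0.37,0.45]$, $[0.45,0.55]$, $[0.55,0.73]$ and $[0.73,1]$ respectively.

To prove \eqref{large}, bound $\bar A$ by its three linear expressions on $[\frac18,0.62]$, $[0.62,0.89]$ and $[0.89,1]$ in turn. The functions $pQ(p)$ and $(1-p)Q(p)$ are convex, so the right side becomes convex between consecutive nodes of Table \ref{tab2}. The left side is concave there, since $((1-p)\Gamma)''\le-0.072$ and $(\lambda\phi)''<0.02$. It remains to compare the two sides at the nodes, which is done in the table.
\end{proof}

Call a cluster \emph{small} if its excess is at most $\frac18$.

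\begin{lemma}\label{tetra}
If $\tau$ is small, then $\Phi(\tau,q)\ge-4\bar A(q)+0.0018\,p$. Otherwise one of the following holds.
\begin{enumerate}
\item[(a)] $\Phi(\tau,q)\ge\frac83\bar A(p)$.
\item[(b)] $p>0.73$, and $\Phi(\tau,q)\ge\frac43m\bar A(p)$ whenever $m\in\{0,1,2\}$ and $\tau$ has at least $m$ small triangles.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=\bar f(p,q)$ if $\tau$ is small, and $x=\phi(p)$ otherwise. Put $I(\ep)=b(\ep)(x+\Gamma(\ep))$, so that $\Phi\ge Z\sum_tI(\ep_t)$ by \eqref{Phi}. On each linear piece of $\Gamma$,
$$I''=-(x+\Gamma+16b^2\Gamma')/(64b^3).$$
This is negative on $[0,p]$, since $x\ge-0.0057$, $\Gamma\ge0.0098$ for $\ep\ge\frac18$, and $b^2>0.06$ for $\ep\le\frac18$. As $\Gamma$ is concave, so is $I$.

Lemma \ref{shares} gives $\sum_t\ep_t\ge2p$. So if $I(p)\ge I(0)$, then
\begin{equation}\label{chord}
\Phi\ge2Z\bigl(I(0)+I(p)\bigr)=\frac Z{\sqrt{3-p}}\bigl((1-p)\Gamma(p)+\lambda(p)x\bigr).
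\end{equation}
Here $Z/\sqrt{3-p}\ge Z(p,p)/\sqrt{3-p}=1/(2Q(p))$.

Let $\tau$ be small. Then $I(p)\ge I(0)$, because $(1-p)\Gamma(p)\ge0.0136(\sqrt{1+p}-1+p)$. In \eqref{chord} split $x$ into $\bar f(0,q)$ and the rest. Since $Z\le Z(0,q)$ and $\lambda/\sqrt{3-p}\le2/\sqrt3$, the part $\bar f(0,q)$ contributes at least $-4\bar A(q)$. By \eqref{small} and $Q\le4.5$, the other terms contribute at least $0.0018p$.

Let $\tau$ not be small. If $I(p)\ge I(0)$, then \eqref{chord} and \eqref{large} give (a). If not, then $x>0$, so $p>0.73$ and $I>0$. Now $b(\frac18)\ge0.9\,b(0)$ and $x\le0.012$, so $I(\frac18)\ge I(0)$. By concavity, small triangles have $I\ge I(0)$ and all triangles have $I\ge I(p)$. Hence $\Phi\ge mZ(I(0)+I(p))$, and \eqref{large} gives (b).
\end{proof}

\begin{proposition}\label{simplex}
We have $\Phi(\tau,1)\ge0$ for each half-segment ending at level $\frac12$, and $\sum_{\tau\subset\sigma}\Phi(\tau,\ep_\sigma)\ge0$ for each simplex $\sigma$.
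\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{tetra} and $\bar A(1)=0$. For the second, put $q=\ep_\sigma$ and $\bar A=\bar A(q)$. Lemma \ref{shares} gives weights $w_\tau\in[0,1]$ with $\sum w_\tau=3$ and $w_\tau q\le\ep_\tau\le q$. By concavity $\bar A(\ep_\tau)\ge w_\tau\bar A$. Every tetrahedron that is small or satisfies (a) therefore has
\begin{equation}\label{linear}
\Phi(\tau,q)\ge\bigl(\tfrac{20}3w_\tau-4\bigr)\bar A.
\end{equation}
If \eqref{linear} holds for all five tetrahedra, summing finishes the proof.

Otherwise some tetrahedron satisfies (b), so $q>0.73$. Then small tetrahedra have $w_\tau<\frac14$, and their number $m$ is at most $2$. Each other tetrahedron shares a small triangle with each of them. As $\bar A(\cdot)$ decreases beyond $0.73$, case (b) gives $\Phi\ge\frac43m\bar A$.

If $m=0$, all five terms are nonnegative. If $m=2$, then \eqref{linear} holds in case (b) too. If $m=1$, the small tetrahedron has $\Phi\ge-4\bar A$, and each of the other four has $\Phi\ge\frac43\bar A\min(2w_\tau,1)$. Their weights are at most $1$ and add up to more than $\frac52$. So these four minima add up to at least $3$, and the total is nonnegative.
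\end{proof}

\section{Discussion}

The estimates of Section 3 combine to give our main result.

\begin{theorem}\label{main}
Let $0<r\le\infty$. Every isometry-invariant random packing of $\HH^4$ by balls of radius $r$, and in particular every periodic one, has density at most $5\sqrt2/\pi^2$. The horoball packing of the Coxeter simplex tiling $\overline S_4$ attains this bound.
\end{theorem}

\begin{proof}
The intensity of an invariant random measure on $\HH^4$ is its expected mass per unit volume. By the mass transport principle \cite{BS}, \cite{BR}, the intensity does not change when mass is moved by a rule that commutes with isometries. We apply this to signed measures, treating the positive and negative parts separately. All intensities below are finite, since $s$ is bounded and a bounded set contains boundedly many points $o_\sigma$. For a periodic packing the argument is simply a summation over a fundamental domain.

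Let the packing have density $\delta$. Take volume minus $F$ times volume restricted to the balls. This signed measure has intensity $1-F\delta$, and is nonnegative outside the cells $\cD_v$. Within $\cD_v$, move its mass to $\partial\cD_v$ along the rays from the center. On the part of $\partial\cD_v$ at level $\frac12$ the result is nonnegative, because there a cone has at least $2\sqrt2>F$ times the volume of its intersection with $B_v$. Each face $\cF_\alpha$ receives the total mass $2\cS(\alpha)$.

By Proposition \ref{edge}, it now suffices to show that the masses
$$\int_{\partial\cF_t}S(t,y)\,d\psi,$$
placed at the points $o_t$, have nonnegative intensity. The arcs of $\partial\cF_t$ at level $\frac12$ contribute nonnegative amounts, by Proposition \ref{triangle} and $f(\frac12)>0$. The rest of $\partial\cF_t$ consists of half-segments. Move the mass of each half-segment to its end. By Proposition \ref{simplex}, every end receives a nonnegative total. Hence $1-F\delta\ge0$. The equality case was computed in Section \ref{sec:vol}.
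\end{proof}

\begin{corollary}
The optimal ball packing density of $\HH^4$ is
$$\delta_{opt}=\frac{5\sqrt2}{\pi^2}=0.71644896\dots.$$
\end{corollary}

Lifting cusps to $\HH^4$ gives a sharp bound for cusp volumes.

\begin{corollary}
In a hyperbolic $4$-orbifold of finite volume, disjoint embedded horoball cusp neighborhoods fill at most the fraction $5\sqrt2/\pi^2$ of the volume. Equality holds for the Coxeter orbifold $\overline S_4$.
\end{corollary}

Theorem \ref{main} concerns the density of a whole packing, and makes no claim about a single Dirichlet--Voronoi cell. We have not classified the packings of density $\delta_{opt}$, nor found the best density for each fixed finite radius. It is also natural to ask whether the density $0.59421\dots$ of \cite{KS5} is optimal in $\HH^5$. The present method would call for an analogue of Theorem \ref{hales} in $\EE^4$.

\begin{thebibliography}{99}

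\bibitem{BS} Benjamini, I., Schramm, O.: Percolation in the hyperbolic plane. \emph{J. Amer. Math. Soc.} \textbf{14} (2001), 487--507.

\bibitem{B78} B\"or\"oczky, K.: Packing of spheres in spaces of constant curvature. \emph{Acta Math. Acad. Sci. Hungar.} \textbf{32} (1978), 243--261.

\bibitem{BF} B\"or\"oczky, K., Florian, A.: \"Uber die dichteste Kugelpackung im hyperbolischen Raum. \emph{Acta Math. Acad. Sci. Hungar.} \textbf{15} (1964), 237--245.

\bibitem{BR} Bowen, L., Radin, C.: Optimally dense packings of hyperbolic space. \emph{Geom. Dedicata} \textbf{104} (2004), 37--59.

\bibitem{EP} Epstein, D.~B.~A., Penner, R.~C.: Euclidean decompositions of noncompact hyperbolic manifolds. \emph{J. Differential Geom.} \textbf{27} (1988), 67--80.

\bibitem{FTL} Fejes T\'oth, L.: \emph{Regular Figures}. Macmillan, New York, 1964.

\bibitem{HM} Haagerup, U., Munkholm, H.~J.: Simplices of maximal volume in hyperbolic $n$-space. \emph{Acta Math.} \textbf{147} (1981), 1--11.

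\bibitem{DSP} Hales, T.~C.: \emph{Dense Sphere Packings: A Blueprint for Formal Proofs}. Cambridge University Press, 2012.

\bibitem{Fly} Hales, T.~C., et al.: A formal proof of the Kepler conjecture. \emph{Forum Math. Pi} \textbf{5} (2017), e2.

\bibitem{JKRT} Johnson, N.~W., Kellerhals, R., Ratcliffe, J.~G., Tschantz, S.~T.: The size of a hyperbolic Coxeter simplex. \emph{Transform. Groups} \textbf{4} (1999), 329--353.

\bibitem{K98} Kellerhals, R.: Ball packings in spaces of constant curvature and the simplicial density function. \emph{J. Reine Angew. Math.} \textbf{494} (1998), 189--203.

\bibitem{KS} Kozma, R.~T., Szirmai, J.: New lower bound for the optimal ball packing density in hyperbolic 4-space. \emph{Discrete Comput. Geom.} \textbf{53} (2015), 182--198.

\bibitem{KS5} Kozma, R.~T., Szirmai, J.: New horoball packing density lower bound in hyperbolic 5-space. arXiv:1809.05411.

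\bibitem{KS69} Kozma, R.~T., Szirmai, J.: New lower bounds for optimal horoball packing density in hyperbolic $n$-space for $6\le n\le9$. arXiv:1907.00595.

\bibitem{M} Marchal, C.: Study of the Kepler's conjecture: the problem of the closest packing. \emph{Math. Z.} \textbf{267} (2011), 737--765.

\bibitem{Sz} Szirmai, J.: Horoball packings related to hyperbolic 24 cell. arXiv:1502.02107.

\end{thebibliography}

\end{document}
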